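\documentclass{llncs}
\usepackage{amsmath,amssymb}
\usepackage{algorithmic}
\let\oldendproof\endproof
\def\endproof{\qed\oldendproof}
\newtheorem{obs}{Observation}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}

\title{Listing All Maximal Cliques in Sparse Graphs in Output-linear Plus Subexponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\begin{document}
\maketitle

\begin{abstract}
Eppstein, L\"offler, and Strash list the maximal cliques of an $n$-vertex graph of degeneracy $d$ in time $O(dn3^{d/3})$, close to the largest output that such a graph can have. We show that the largest possible output can be replaced by the actual output, at an additive cost that is subexponential in~$d$. Our randomized algorithm takes expected time $O(\sigma)+n2^{O(d^{6/7}\log^2 d)}$, where $\sigma$ is the total size of the maximal cliques. Its main ingredient lists the $\mu$ maximal cliques of an arbitrary $n$-vertex graph, each as a union of two stored sets, in expected time $O(\mu)+2^{O(n^{6/7}\log^2 n)}$. It does so by building a factorized representation of size $o(\mu)+2^{O(n^{6/7}\log^2 n)}$. In this size bound, the exponent $6/7$ cannot be lowered below $1/2$.
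\end{abstract}

\section{Introduction}

Listing maximal cliques is a basic step in the analysis of social and biological networks, and one of the oldest problems in graph enumeration. Because the answer may be exponentially long, the natural goal is an algorithm that takes about as long as it takes to write the answer down. Two lines of work approach this goal.

The first compares the running time with the largest possible answer. An $n$-vertex graph has at most $3^{n/3}$ maximal cliques~\cite{MM65}, and Tomita et al.~\cite{TTT06} showed that a version of the Bron--Kerbosch algorithm~\cite{BK73} runs in time $O(3^{n/3})$ when its output is compressed. Eppstein, L\"offler, and Strash~\cite{ELS10} carried this over to sparse graphs. They showed that a graph of degeneracy $d$ can have $(n-d)3^{d/3}$ maximal cliques, and that time $O(dn3^{d/3})$ suffices to list them. These bounds match the output only for graphs that are close to extremal. For a graph with $n\cdot1.1^d$ maximal cliques they exceed it by an exponential factor.

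The second line, begun by Tsukiyama et al.~\cite{TIAS77} in 1977, compares the running time with the actual answer~\cite{CN85,CR18,CGMV16,MU04,Man19,Man26}. Its bounds lose a polynomial factor on every clique. The best we know of are more than quadratic per clique, in $n$ for general graphs and in $d$ for sparse ones.

We obtain a bound with neither loss. The output size appears with a constant coefficient, and the remaining term is subexponential in~$d$. Let $\mu$ be the number of maximal cliques and $\sigma$ the sum of their sizes. Our results are as follows.
\begin{itemize}
\item The maximal cliques of an $n$-vertex graph of degeneracy $d$ can be written out in expected time
\[O(\sigma)+n\,2^{O(d^{6/7}\log^2 d)},\]
with error probability at most $1/\sigma$. This is optimal, up to a constant factor, on every individual graph whose output is at least as large as the second term.
\item The maximal cliques of any $n$-vertex graph can be listed, without error, in expected time $O(\mu)+2^{O(n^{6/7}\log^2 n)}$ and subexponential working space. Each clique is reported as a pair of pointers to two sets whose union it is.
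\item For every constant $c$, the maximal cliques of any $n$-vertex graph have a factorized representation of size $\mu/n^c+2^{O(n^{6/7}\log^2 n)}$, which can be built within that much expected time. On the other hand, some graphs with $2^{\Omega(\sqrt n)}$ maximal cliques have no such representation of size less than~$\mu$.
\end{itemize}

The reason behind these results is that, once maximal cliques are numerous, almost every one of them can be changed in many places independently. We choose a random region of the graph and group together the cliques that agree outside it. Most groups are large, so we can afford polynomial time for each group. The possible behaviors of a group inside its region are few enough to tabulate. The region has to depend on the clique, however, and the main algorithmic difficulty is to move from group to group without visiting their members.

Our results are asymptotic. They do not improve on polynomial-delay algorithms for graphs with few cliques, and we do not propose the algorithm for practical use.

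\section{Preliminaries}

We use a word RAM with access to random words, in which a word can hold $\sigma$ and any address in use. Logarithms are binary. Our compressed output has the following form, a simple case of the factorized representations used for databases~\cite{OZ15}.

\begin{definition}[factorized list]
A \emph{bundle} is a pair $(T,\A)$, where $T$ is a vertex set and $\A$ is a nonempty list of distinct vertex sets disjoint from~$T$. It represents the sets $T\cup a$ with $a\in\A$. A \emph{factorized list} of a set family is a collection of bundles that represent each member of the family exactly once, and nothing else. Several bundles may point to the same list~$\A$. The \emph{size} of a factorized list is the number of bundles plus the total number of entries in the distinct lists.
\end{definition}

\subsection{Degeneracy}

A graph $G$ has degeneracy at most $d$ if its vertices can be ordered so that none has more than $d$ later neighbors. An ordering achieving the least such $d$ can be found in linear time~\cite{MB83}. We fix one, and we assume $d\ge2$ in time bounds.

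Let $G_v$ be the subgraph induced by the later neighbors of~$v$. A \emph{local clique} is a set $\{v\}\cup K$, where $K$ is a maximal clique of~$G_v$ (with $K=\emptyset$ if $G_v$ is empty). Equivalently, it is a clique that cannot be extended by any vertex that comes after its first vertex. The following lemma is a variant of facts used by Manoussakis~\cite{Man19}.

\begin{lemma}\label{lem:local}
Every maximal clique of $G$ is local, and there are at most $\sigma$ local cliques. A local clique fails to be maximal in $G$ if and only if it is obtained from another local clique by deleting the first vertex.
\end{lemma}

\begin{proof}
The first claim is immediate. Let $K$ be a local clique with first vertex $v$, and extend it to a maximal clique~$C$. Only vertices before $v$ are added, so the pair $(C,v)$ determines~$K$. There are $\sigma$ such pairs.

If $K$ is not maximal, let $u$ be the last vertex adjacent to all of~$K$. It precedes $v$, and by its choice $\{u\}\cup K$ is local. The converse is clear.
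\end{proof}

\subsection{The Algorithm of Tsukiyama et al.}

It is convenient to pass to the complement and work with independent sets. Let $H$ be a graph on the vertices $1,\dots,h$ that has $\mu$ maximal independent sets. For a set $T$, let $N(T)$ be the set of vertices with a neighbor in $T$, and let $N[T]=T\cup N(T)$. Put $V_i=\{1,\dots,i\}$, and let $\M_i$ be the family of maximal independent sets of $H[V_i]$. Distinct members of $\M_i$ extend to distinct members of $\M_h$, so $|\M_i|\le\mu$. The vertices left \emph{free} by $T$ at level $i$ are
\[F_i(T)=V_i\setminus N[T].\]

\begin{obs}\label{obs:free}
If $T\subseteq V_i$ is independent, the members of $\M_i$ that contain $T$ are exactly the sets $T\cup a$ with $a$ a maximal independent set of $H[F_i(T)]$.
\end{obs}

Tsukiyama et al.~\cite{TIAS77} arrange $\M_0,\dots,\M_h$ in a tree. The \emph{parent} $\pi(J)\in\M_{i-1}$ of $J\in\M_i$ is the greedy extension of $J\setminus\{i\}$: scan $V_{i-1}$ in increasing order, adding each vertex that has no neighbor in the current set. For $X\subseteq\{i\}$, say that $x$ is an \emph{$X$-guard} of $u$ if $x=u$, or if $x$ is a neighbor of $u$ that satisfies $x<u$ or $x\notin N(X)$.

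\begin{lemma}\label{lem:parent}
Let $J\in\M_i$ and $X=J\cap\{i\}$, and let $P\subseteq V_{i-1}$ be independent. Then $P=\pi(J)$ if and only if $J=(P\setminus N(X))\cup X$ and every vertex of $V_{i-1}$ has an $X$-guard in~$P$.
\end{lemma}

\begin{proof}
If $P=\pi(J)$, then $(P\setminus N(X))\cup X$ is independent and contains $J$, so it equals~$J$. It remains to determine when the greedy extension of $P\setminus N(X)$ is~$P$. If the scan has agreed with $P$ before reaching $u$, its current set is $(P\setminus N(X))\cup\{x\in P: x<u\}$. It then keeps $u$ if $u\in P$, and it rejects $u\notin P$ exactly when $u$ has an $X$-guard in~$P$.
\end{proof}

\section{The Algorithm}

We first construct a factorized list of $\M_h$ for an arbitrary graph~$H$. At the end of the section we apply the construction to the complements of the graphs~$G_v$.

We assume that $h$ exceeds a sufficiently large constant, since otherwise brute force will do. Let $\lambda$ be an integer with $\log h\le\lambda\le h^{1/14}$. Our aim is to form groups of at least $2^\lambda$ sets. Put
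\begin{gather*}
\kappa=(h/\lambda^4)^{1/7},\qquad g=h/\kappa=\kappa^6\lambda^4,\qquad s=\kappa\lambda,\qquad \Delta=\kappa^2\lambda,\\
p=8\lambda/g,\qquad L=\lceil g\rceil,\qquad k=32g.
\end{gather*}
Sets of size $O(g)$ will count as small. The parameters are chosen so that
\begin{equation}\label{eq:par}
hs/\Delta=g\qquad\text{and}\qquad hp\Delta^2=8g/s.
\end{equation}

The algorithm draws a set $W$ that contains each vertex with probability $1/\kappa$, and sets $Y_1,\dots,Y_L$ that contain each vertex with probability~$p$. All choices are independent. It repeats the draw until
\begin{equation}\label{eq:good}
|W|\le2g\quad\text{and every vertex lies in at most $2pL$ of the sets $Y_j$.}
\end{equation}
By Chernoff bounds, a draw fails with probability at most $e^{-g/3}+he^{-8\lambda/3}\le1/2$. Below we compute probabilities for a single unconditioned draw. Conditioning on~\eqref{eq:good} at most doubles them.

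\paragraph{Regions and stems.}
Fix a level $i$ and an independent set $S\subseteq W\cap V_i$, and let $A=F_i(S)$. We find a sparse part $B$ of $A$ by removing large neighborhoods, in the manner of Kleitman and Winston~\cite{KW82}. Start with $B=A\setminus W$. While some vertex of $A$ has at least $\Delta$ neighbors in $B$, take the first such vertex and delete its neighbors from~$B$. This ends after at most $h/\Delta$ rounds, and then every vertex of $A$ has fewer than $\Delta$ neighbors in~$B$. For $y\in B$ and $1\le j\le L$, define
\[Z(y)=N[\,N(y)\cap B\,]\cap(A\setminus W),\qquad U_{i,j}(S)=\bigcup_{y\in Y_j\cap B}Z(y).\]
We call $U_{i,j}(S)$ a \emph{region}. It is disjoint from $W$ and computable in polynomial time.

\begin{lemma}\label{lem:spread}
Fix $i$ and~$S$. Every vertex lies in at most $2\Delta^2$ of the sets $Z(y)$. If~\eqref{eq:good} holds, then for every sequence of at most $2h$ vertices there is a $j$ such that at most $k$ of its terms lie in $U_{i,j}(S)$.
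\end{lemma}

\begin{proof}
If $u\in Z(y)$, then $u\in A$, and $y$ is a neighbor in $B$ of a vertex of $N[u]\cap B$. This leaves at most $(\Delta+1)\Delta\le2\Delta^2$ choices for~$y$. Under~\eqref{eq:good}, every vertex therefore lies in at most $4p\Delta^2L$ of the $L$ regions. On average over $j$, the number of terms in the region is at most $8hp\Delta^2=64g/s\le k$.
\end{proof}

The \emph{$j$-stem} of $J\in\M_i$ is $T=J\setminus U$, where $U=U_{i,j}(J\cap W)$. Since $T\cap W=J\cap W$, the stem determines its region. The members of $\M_i$ with $j$-stem $T$ form the \emph{fiber} of~$T$. They are exactly the sets $J'\in\M_i$ with $J'\setminus U=T$. For each $i$ and $j$, the fibers partition~$\M_i$.

We now show that most sets lie in large fibers. Let $J\in\M_i$, and form $A$ and $B$ from $S=J\cap W$. Call $J$ \emph{thin} if every vertex of $A$ has at most $s$ neighbors in~$J$. A vertex with more neighbors in $J$ can belong to $A$ only if $W$ misses all of them. Hence, for each fixed~$J$,
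\begin{equation}\label{eq:thin}
\Pr[J\text{ is not thin}]\le h(1-1/\kappa)^s\le he^{-\lambda}.
\end{equation}
Let $Q\subseteq J$ consist of $J\setminus B$ together with the first neighbor in $J$ of each vertex of $(W\cap V_i)\setminus J$. This is the part of $J$ that we will leave unchanged. Call a vertex \emph{active} for $J$ if it lies in $(B\cap F_i(Q))\setminus J$. These definitions involve $W$ but not the sets~$Y_j$.

\begin{lemma}\label{lem:active}
Fix $W$ with $|W|\le2g$. At most $(h+1)^{4g}$ thin members of $\M_i$ have fewer than $g$ active vertices.
\end{lemma}

\begin{proof}
Since $J$ is independent, $J\setminus W$ is contained in the initial set $B=A\setminus W$. If $J$ is thin, each round deletes at most $s$ of its vertices from $B$, for a total of at most $hs/\Delta=g$. Every vertex of $W$ contributes at most one further element to $Q$, so $|Q|\le3g$.

The set $Q$ determines $S=Q\cap W$, and hence~$B$. Moreover, $J\setminus Q$ consists of the vertices of $B\cap F_i(Q)$ that are not active. So $J$ is determined by $Q$ and its active vertices.
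\end{proof}

\begin{lemma}\label{lem:stems}
For every $i$ and $j$, the expected number of distinct $j$-stems of members of $\M_i$, conditioned on~\eqref{eq:good}, is $O(h\mu2^{-\lambda}+(h+1)^{4g})$.
\end{lemma}

\begin{proof}
Fix $W$ and a set $J\in\M_i$ with at least $g$ active vertices. Say that two active vertices \emph{conflict} if they are adjacent or have a common neighbor in~$B$. Each conflicts with at most $2\Delta^2$ others.

Reveal, one active vertex at a time, whether it lies in~$Y_j$. When it does, select it and discard the unexamined vertices that conflict with it. Stop after $\lambda$ selections. At most $2\Delta^2\lambda\le g/2$ vertices are discarded. So if the process runs out of vertices, its first $\lceil g/2\rceil$ trials had fewer than $\lambda$ successes. Let $\xi$ be the number of successes in that many independent trials. By Markov's inequality applied to $2^{-\xi}$,
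\[\Pr[\xi<\lambda]\le2^\lambda(1-p/2)^{g/2}\le2^\lambda e^{-2\lambda}\le2^{-\lambda}.\]

Suppose that a set $Y$ of $\lambda$ vertices is selected. For each $I\subseteq Y$, extend the independent set $(J\setminus N(I))\cup I$ to some $J_I\in\M_i$. An active vertex has no neighbor in $Q$, so all its neighbors in $J$ lie in $B$, and $Q\subseteq J_I$. Each $y\in Y\setminus I$ has a neighbor in $J$, and that neighbor remains in $J_I$ because $Y$ has no conflicts. Thus $J_I\cap Y=I$, and the $2^\lambda$ sets $J_I$ are distinct.

We claim that they all lie in the fiber of~$J$. A vertex of $J\setminus J_I$ lies in $N(y)\cap B\subseteq Z(y)$ for some $y\in I$. Now let $u\in J_I\setminus J$. It has no neighbor in~$Q$. Hence $u\in A$, because $S\subseteq Q$, and $u\notin W$, by the definition of~$Q$. By maximality $u$ has a neighbor in $J$. That neighbor is not in $J_I$, so it lies in $N(y)\cap B$ for some $y\in I$. Therefore $u\in Z(y)$. So $J_I$ and $J$ agree outside $U_{i,j}(S)$, as claimed.

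There are at most $\mu2^{-\lambda}$ fibers with at least $2^\lambda$ members. A set in any other fiber is not thin, or is counted by Lemma~\ref{lem:active}, or has at least $g$ active vertices and a selection process that runs out. The result follows from~\eqref{eq:thin} and linearity of expectation.
\end{proof}

\paragraph{Moving between stems.}
A \emph{node} at level $i$ is a triple $(i,j,T)$ such that $T$ is the $j$-stem of a member of $\M_i$ and $|F_i(T)|\le k$. Its \emph{leader} is the first member of its fiber, where of two sets the earlier is the one containing the least element of their symmetric difference. We visit the nodes by reverse search~\cite{AF96}. Each node will be reached from a node whose fiber contains the parent of its leader.

A \emph{step} consists of a node $(i-1,j,T)$, a set $X\subseteq\{i\}$, and an index $j'\le L$. For a step, define
\begin{align*}
C&=U_{i-1,j}(T\cap W)\cap F_{i-1}(T), & T'&=(T\setminus N(X))\cup X,\\
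D&=\{u\in V_{i-1}: u\text{ has no $X$-guard in }T\}, & U'&=U_{i,j'}(T'\cap W),\\
D'&=F_i(T'\setminus U').
\end{align*}
The step is \emph{narrow} if $|D|\le k$ and $|D'|\le2k$. For $a\subseteq C$, put $P=T\cup a$ and $J=T'\cup(a\setminus N(X))$, so that $J=(P\setminus N(X))\cup X$. Since $a$ misses $W$, we have $J\cap W=T'\cap W$. Thus the new region is $U'$ for every choice of~$a$. We call $a$ \emph{productive} if
\begin{enumerate}
\item $P$ is independent and contains an $X$-guard of every vertex of $V_{i-1}$,
\item $J\in\M_i$, and
\item $(i,j',J\setminus U')$ is a node and $J$ is its leader.
\end{enumerate}
In that case the step and $a$ \emph{produce} this node. The third condition is what keeps us from producing a node once for each member of its fiber.

\begin{lemma}\label{lem:key}
For fixed $H$, the productive sets of a narrow step are determined by its \emph{key}
\[(i,\;X,\;C,\;D,\;D',\;U'\cap D',\;T'\cap U').\]
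The key has $O(g\log h)$ bits, and the productive sets can be computed from it in time $2^{O(g)}$.
\end{lemma}

\begin{proof}
We have $C\subseteq F_{i-1}(T)\subseteq D$. Also $T'\cap U'\subseteq D'$, because $T'$ is independent. So each set in the key has at most $2k$ elements.

Condition 1 says that $a$ is independent and contains an $X$-guard of every vertex of~$D$. Put $T_0=T'\setminus U'$ and
\[b=J\setminus T_0=(T'\cap U')\cup(a\setminus N(X)).\]
By Observation~\ref{obs:free}, condition 2 says that $b$ is a maximal independent set of $H[D']$. When this holds, the new stem is $T_0\cup(b\setminus U')$, and its free set is $D'\setminus N[b\setminus U']$. Its fiber consists of the sets $T_0\cup b'$, where $b'$ is a maximal independent set of $H[D']$ with $b'\setminus U'=b\setminus U'$. The order of these sets does not depend on~$T_0$. So all three conditions can be checked from the key, by trying all subsets of $C$ and of~$D'$.
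\end{proof}

Now consider a node $\nu=(i,j',T^*)$ with $i\ge1$ and leader~$J$. Let $P=\pi(J)$ and $X=J\cap\{i\}$. Call an index $j$ \emph{admissible} for $\nu$ if, for the $j$-stem $T$ of $P$, the triple $(i-1,j,T)$ is a node and forms a narrow step with $X$ and~$j'$. Given $J$, this can be tested in polynomial time.

\begin{lemma}\label{lem:adm}
Every node $\nu$ at a positive level has an admissible index. For each $j$, the narrow steps from nodes with index $j$ produce $\nu$ exactly once if $j$ is admissible, and otherwise not at all.
\end{lemma}

\begin{proof}
For each $u\in V_{i-1}$, choose an $X$-guard of $u$ in $P$, as Lemma~\ref{lem:parent} allows. For each $u\in V_i\setminus F_i(T^*)$, choose a vertex of $T^*\cap N[u]$. By Lemma~\ref{lem:spread}, some region $U=U_{i-1,j}(P\cap W)$ contains at most $k$ of these choices, counted with multiplicity. Let $T=P\setminus U$.

A vertex lies in $D$ only if its chosen guard lies in $U$, so $|D|\le k$. Since $F_{i-1}(T)\subseteq D$, the triple $(i-1,j,T)$ is a node. Next, $T'=J\setminus U$, so $T'\setminus U'=T^*\setminus U$. A vertex of $D'$ therefore lies in $F_i(T^*)$ or has its chosen vertex of $T^*$ in~$U$. Hence $|D'|\le2k$, and $j$ is admissible.

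If $j$ is admissible, then $a=P\setminus T$ is a subset of $C$ and produces~$\nu$. Conversely, suppose that a narrow step from $(i-1,j,T)$ produces $\nu$ with a set~$a$. Lemma~\ref{lem:parent} gives $T\cup a=\pi(J)$, and $T$ is the $j$-stem of this set. So $j$ is admissible, and the step and $a$ are determined by $\nu$ and~$j$.
\end{proof}

\paragraph{Reporting each set once.}
A set $J\in\M_h$ may lie in the fibers of several nodes, and we must choose one of them without looking at $J$ individually. Let $S=J\cap W$ and $A=F_h(S)$, and abbreviate $U_r=U_{h,r}(S)$. Give each $x\in A$ the weight $w(x)=|N[x]\cap A|$, and let the weight of a set be the sum of the weights of its elements. The \emph{type} of $J$ is the least $r\in\{1,\dots,\lambda\}$ with $w(J\cap U_r)\le k$. If there is no such $r$, the type is~$0$. For a node $\nu=(h,j,T)$, let $\A_r(\nu)$ list the sets $J\setminus T$ for the members $J$ of its fiber that have type~$r$.

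\begin{lemma}\label{lem:type}
\begin{enumerate}
\item[(a)] If $J\in\M_h$ has type $r\ge1$, then its $r$-stem gives a node. Whatever its type, its $j$-stem gives a node for some~$j$.
\item[(b)] Each $J\in\M_h$ has type $0$ with probability $O(h2^{-\lambda})$.
\item[(c)] The lists $\A_0(\nu),\dots,\A_\lambda(\nu)$ are determined by a key of $O(g\lambda)$ bits. The key can be computed from $\nu$ in polynomial time, and the lists from the key in time $2^{O(g)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Each vertex of $F_h(J\setminus U_r)$ lies in $A$ and in $N[x]$ for some $x\in J\cap U_r$. So this free set has at most $w(J\cap U_r)$ elements. For the second claim, choose a vertex of $J\cap N[u]$ for each vertex $u$ and apply Lemma~\ref{lem:spread}.

(b) Fix $W$, and suppose that $J$ is thin. Then $w(J\cap A)=\sum_{u\in A}|N[u]\cap J|\le hs$. By Lemma~\ref{lem:spread}, each vertex lies in $U_r$ with probability at most $2p\Delta^2$. By~\eqref{eq:par}, the expectation of $w(J\cap U_r)$ is at most $2hsp\Delta^2=16g=k/2$. The events $w(J\cap U_r)>k$ are independent for $r=1,\dots,\lambda$, and each has probability at most $1/2$. Adding~\eqref{eq:thin} gives the bound.

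(c) Let $C=U_j\cap F_h(T)$. The key consists of $F_h(T)$, the set $C$, the weights of the vertices of $C$, and, for each $r\le\lambda$, the number $w(T\cap U_r)$ and the subset $C\cap U_r$ of~$C$. This takes $O(k\log h+\lambda(\log h+k))=O(g\lambda)$ bits. The fiber consists of the sets $T\cup a$ for which $a\subseteq C$ is a maximal independent set of $H[F_h(T)]$. The type of $T\cup a$ is determined by the sums $w(T\cap U_r)+w(a\cap U_r)$.
\end{proof}

Figure~\ref{fig:alg} shows the algorithm. As in the method of the Four Russians~\cite{ADKF70}, the lists of Lemmas~\ref{lem:key} and~\ref{lem:type}(c) are computed only once for each key. We store them in a trie indexed by the key, so a later request takes polynomial time and returns a pointer.

\begin{figure}[tb]
{\bf proc} ListBundles($H$)
\begin{algorithmic}[1]
\STATE draw $W,Y_1,\dots,Y_L$ until~\eqref{eq:good} holds
\FOR{$j=1,\dots,L$}
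  \STATE Visit($0,j,\emptyset$)
\ENDFOR
\end{algorithmic}
\medskip
{\bf proc} Visit($\nu$), where $\nu=(i,j,T)$
\begin{algorithmic}[1]
\IF{$i<h$}
  \FOR{each narrow step from $\nu$ and each of its productive sets}
    \STATE let $\nu'$ be the node produced
    \STATE {\bf if} $j$ is the least admissible index for $\nu'$ {\bf then} Visit($\nu'$)
  \ENDFOR
\ELSE
  \STATE {\bf if} $j\le\lambda$ and $\A_j(\nu)$ is nonempty {\bf then} report the bundle $(T,\A_j(\nu))$
  \FOR{each $a\in\A_0(\nu)$}
    \STATE {\bf if} $j$ is least such that the $j$-stem of $T\cup a$ gives a node {\bf then} report $(T\cup a,\{\emptyset\})$
  \ENDFOR
\ENDIF
\end{algorithmic}
\caption{Constructing a factorized list of the maximal independent sets of $H$.}
\label{fig:alg}
\end{figure}

\begin{theorem}\label{thm:correct}
The bundles reported by \emph{ListBundles} always form a factorized list of $\M_h$.
\end{theorem}

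\begin{proof}
The nodes at level $0$ are the triples $(0,j,\emptyset)$. By Lemma~\ref{lem:adm} and induction on the level, every node is visited exactly once. By Lemma~\ref{lem:type}(a), a set of type $r\ge1$ is reported at the node given by its $r$-stem, and a set of type $0$ is reported at the node of least index whose fiber contains it. No set is reported anywhere else.
\end{proof}

\begin{theorem}\label{thm:time}
\emph{ListBundles} runs in expected time
\[\mu\,2^{-\lambda}h^{O(1)}+2^{O(h^{6/7}\lambda^2)}\]
and working space $2^{O(h^{6/7}\lambda^2)}$, where the implied constants are absolute. Consequently, the $\mu$ maximal independent sets, or the $\mu$ maximal cliques, of any $h$-vertex graph can be listed as pairs of pointers in expected time $O(\mu)+2^{O(h^{6/7}\log^2h)}$.
\end{theorem}

\begin{proof}
There are $2^{O(g\lambda)}$ possible keys, and each needs time and space $2^{O(g)}$. Since $g\lambda=h^{6/7}\lambda^{11/7}$, the tables fit within the stated bounds. The recursion has depth $h$ and needs only polynomial additional space.

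Each node has at most $2L$ steps, each taking polynomial time to set up. Every productive set that we read also takes polynomial time, which we charge to the node it produces. By Lemma~\ref{lem:adm}, a node is charged at most $L$ times. A set of type $0$ is examined at most $L$ times, in polynomial time each. Lists of positive type are passed by pointer and are not read. The time outside the tables is therefore $h^{O(1)}$ per node and per set of type~$0$. Lemma~\ref{lem:stems}, summed over $i$ and $j$, and Lemma~\ref{lem:type}(b) give the first claim.

For the second, take $\lambda=\lceil c\log h\rceil$ with $c$ a constant large enough to make the first term $O(\mu)$. Whenever a bundle $(T,\A)$ is reported, walk through $\A$ and output a pointer to $T$ with a pointer to each entry. For cliques, first complement the graph.
\end{proof}

\begin{theorem}\label{thm:sparse}
There is a randomized algorithm that, given an $n$-vertex graph $G$ of degeneracy $d$, writes out its maximal cliques in expected time
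\[O(\sigma)+n\,2^{O(d^{6/7}\log^2d)}.\]
It writes only maximal cliques, never repeats one, and omits none with probability at least $1-1/\sigma$.
\end{theorem}

\begin{proof}
Give each vertex a random string of three words. Let the fingerprint $\varphi(K)$ of a vertex set be the exclusive or of the strings of its vertices. We keep a hash table of fingerprints, initially empty, with constant expected amortized time per operation~\cite{CW79}.

Process the vertices $v$ in degeneracy order. Build the complement of $G_v$ in time $O(d^2)$ and run ListBundles on it. Compute the fingerprint of each list entry when it is stored, and of the first component of each bundle when it is reported. This costs polynomial time in the size of $G_v$ per entry and per bundle, so the analysis of Theorem~\ref{thm:time} is unchanged. For each maximal clique $K=T\cup a$ of $G_v$, we now obtain $\varphi(K)$ and $\varphi(\{v\}\cup K)$ in constant time. If the latter is absent from the hash table, write out $\{v\}\cup K$. In either case, insert $\varphi(K)$.

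By Lemma~\ref{lem:local}, the fingerprint of a nonmaximal local clique has been inserted before that clique is tested. A maximal clique is rejected only if its fingerprint equals that of a different set. There are at most $\sigma^2$ pairs of a tested set and an inserted set, and two different sets collide with probability at most $\sigma^{-3}$. This gives the error bound.

The graphs $G_v$ have at most $d$ vertices each, and by Lemma~\ref{lem:local} they have at most $\sigma$ maximal cliques in total. Writing the output takes time $O(\sigma)$. Summing the bound of Theorem~\ref{thm:time} over $v$ completes the proof.
\end{proof}

\section{Worst-case Bounds on the Size of Factorized Lists}

Our algorithm can afford polynomial time per bundle because it needs far fewer bundles than there are cliques. A saving of this kind is possible only above a threshold of the form $2^{n^{\Omega(1)}}$.

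\begin{theorem}\label{thm:size}
For every constant $c$, the $\mu$ maximal cliques of any $n$-vertex graph have a factorized list of size at most $\mu/n^c+2^{O(n^{6/7}\log^2n)}$, which can be built within that much expected time. For every $n$, there is an $n$-vertex graph with $\mu\ge2^{\sqrt{2n}-3}$ maximal cliques for which every factorized list has size at least~$\mu$.
\end{theorem}

\begin{proof}
We again work with independent sets in the complement.

\paragraph{An Upper Bound.}
The size of the factorized list built by ListBundles is at most its running time. Apply Theorem~\ref{thm:time} with $\lambda$ a sufficiently large multiple of $\log n$.

\paragraph{A Lower Bound.}
Let $r$ be the largest integer with $r(r+3)/2\le n$, so that $r\ge\sqrt{2n}-3$. Take vertices $x_1,\dots,x_r$, and for $1\le i\le j\le r$ a vertex $z_{ij}$ adjacent to $x_i$ and~$x_j$. Pad the graph with isolated vertices, which belong to every maximal independent set and which we ignore. The maximal independent sets are exactly the $2^r$ sets
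\[J(I)=\{x_i: i\notin I\}\cup\{z_{ij}: i,j\in I\},\qquad I\subseteq\{1,\dots,r\}.\]

Suppose that two bundles $(T,\A)$ and $(T',\A)$ share a list with two entries $a\ne a'$. Write the four distinct sets $T\cup a$, $T'\cup a'$, $T\cup a'$, $T'\cup a$ as $J(I_1),\dots,J(I_4)$, in this order. Every vertex occurs as often in the first two sets as in the last two. Applied to the vertices $z_{ii}$, this shows that the pairs $(I_1,I_2)$ and $(I_3,I_4)$ have the same intersection and the same symmetric difference~$R$. For $i<j$ in $R$, the vertex $z_{ij}$ occurs in one of $J(I_1),J(I_2)$ exactly when $i$ and $j$ lie in the same one of $I_1,I_2$, and likewise for the other pair. The two pairs therefore split $R$ in the same way. Hence $\{I_1,I_2\}=\{I_3,I_4\}$, a contradiction.

So each list with more than one entry belongs to a single bundle. Every represented set can then be charged to its own bundle or its own list entry, and the size is at least~$\mu$.
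\end{proof}

Adding up the lengths of the lists over all bundles gives~$\mu$. Thus, above the threshold, maximal cliques can be counted exactly in time sublinear in their number. The lower bound concerns only factorized lists, and it does not exclude faster listing by other methods.

\section{Comparison with Other Algorithms}

For $d$ divisible by $3$ and $n\ge d+3$, the bound of Eppstein, L\"offler, and Strash~\cite{ELS10} on the number of maximal cliques gives $\sigma\le(d+1)(n-d)3^{d/3}$. Since $n\le(d+1)(n-d)$, the expected time in Theorem~\ref{thm:sparse} is then $O(d(n-d)3^{d/3})$, which is optimal in the worst case. When $\sigma\le n\gamma^d$ for a constant $\gamma<3^{1/3}$, our bound is smaller than theirs by a factor exponential in~$d$. Their algorithm has the advantages of being simple and deterministic and of using polynomial space.

Among output-sensitive algorithms, that of Chiba and Nishizeki~\cite{CN85} takes time $O(d^2n)$ per clique. Makino and Uno~\cite{MU04} use one $n\times n$ matrix product per clique. Comin and Rizzi~\cite{CR18} batch these products and obtain time $O(n^{2.094})$ per clique after polynomial preprocessing. Both matrix methods compute $\Theta(n^2)$ entries for each clique, so faster matrix multiplication alone cannot make them subquadratic. For sparse graphs, Manoussakis obtained time polynomial in $d$ per clique~\cite{Man19}, and recently a delay of about $d^{3.37}$~\cite{Man26}. Theorem~\ref{thm:sparse} uses the same decomposition into the graphs $G_v$, but spends constant amortized time on each local clique. Our bounds concern total time, and we make no claim about delay.

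Constant amortized time was known for maximal independent sets in graphs of bounded degree~\cite{Epp09}. Theorem~\ref{thm:time} achieves it in every graph, provided that the sets are numerous enough.

Finally, recent work refuting the Exponential Time Hypothesis gives subexponential algorithms for counting problems such as \#$k$-SAT; see Gaspers~\cite{Gas26}. Using such an algorithm to guide a backtracking search would multiply the output size by a subexponential factor, whereas our subexponential term is additive. Our proofs do not use those results.

\section{Conclusion}

The exponential term in the time for listing the maximal cliques of a sparse graph is needed only for writing them down. Apart from time proportional to the output, $2^{O(d^{6/7}\log^2d)}$ time per vertex suffices.

We have not shown that time $O(\sigma)+nd^{O(1)}$ is possible, and this remains the main question. By Theorem~\ref{thm:size}, it cannot be reached by building short factorized lists. For those lists, the best exponent lies between $1/2$ and $6/7$. We also do not know whether our time bounds can be achieved deterministically or in polynomial space.

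\begin{thebibliography}{99}

\bibitem{ADKF70}
V.~L. Arlazarov, E.~A. Dinic, M.~A. Kronrod, and I.~A. Farad\v{z}ev.
On economical construction of the transitive closure of a directed graph.
\emph{Soviet Math. Dokl.} 11:1209--1210, 1970.

\bibitem{AF96}
D.~Avis and K.~Fukuda.
Reverse search for enumeration.
\emph{Discrete Appl. Math.} 65:21--46, 1996.

\bibitem{BK73}
C.~Bron and J.~Kerbosch.
Algorithm 457: finding all cliques of an undirected graph.
\emph{Commun. ACM} 16(9):575--577, 1973.

\bibitem{CW79}
J.~L. Carter and M.~N. Wegman.
Universal classes of hash functions.
\emph{J. Comput. Syst. Sci.} 18(2):143--154, 1979.

\bibitem{CN85}
N.~Chiba and T.~Nishizeki.
Arboricity and subgraph listing algorithms.
\emph{SIAM J. Comput.} 14(1):210--223, 1985.

\bibitem{CR18}
C.~Comin and R.~Rizzi.
An improved upper bound on maximal clique listing via rectangular fast matrix multiplication.
\emph{Algorithmica} 80, 2018, arXiv:1506.01082.

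\bibitem{CGMV16}
A.~Conte, R.~Grossi, A.~Marino, and L.~Versari.
Sublinear-space bounded-delay enumeration for massive network analytics: maximal cliques.
\emph{Proc. ICALP}, 2016.

\bibitem{Epp09}
D.~Eppstein.
All maximal independent sets and dynamic dominance for sparse graphs.
\emph{ACM Trans. Algorithms} 5(4):A38, 2009.

\bibitem{ELS10}
D.~Eppstein, M.~L\"offler, and D.~Strash.
Listing all maximal cliques in sparse graphs in near-optimal time.
\emph{Proc. ISAAC}, 2010, arXiv:1006.5440.

\bibitem{Gas26}
S.~Gaspers.
A refutation of \#ETH via Ring CSPs, and its algorithmic consequences.
arXiv:2612.34699.

\bibitem{KW82}
D.~J. Kleitman and K.~J. Winston.
On the number of graphs without 4-cycles.
\emph{Discrete Math.} 41(2):167--172, 1982.

\bibitem{MU04}
K.~Makino and T.~Uno.
New algorithms for enumerating all maximal cliques.
\emph{Proc. SWAT}, LNCS 3111, pp.~260--272, 2004.

\bibitem{Man19}
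G.~Manoussakis.
A new decomposition technique for maximal clique enumeration for sparse graphs.
\emph{Theor. Comput. Sci.} 770:25--33, 2019.

\bibitem{Man26}
G.~Manoussakis.
Maximal clique enumeration with delay depending only on the degeneracy.
arXiv:2612.50245.

\bibitem{MB83}
D.~W. Matula and L.~L. Beck.
Smallest-last ordering and clustering and graph coloring algorithms.
\emph{J. ACM} 30(3):417--427, 1983.

\bibitem{MM65}
J.~W. Moon and L.~Moser.
On cliques in graphs.
\emph{Israel J. Math.} 3(1):23--28, 1965.

\bibitem{OZ15}
D.~Olteanu and J.~Z\'avodn\'y.
Size bounds for factorised representations of query results.
\emph{ACM Trans. Database Syst.} 40(1):A2, 2015.

\bibitem{TTT06}
E.~Tomita, A.~Tanaka, and H.~Takahashi.
The worst-case time complexity for generating all maximal cliques and computational experiments.
\emph{Theor. Comput. Sci.} 363(1):28--42, 2006.

\bibitem{TIAS77}
S.~Tsukiyama, M.~Ide, H.~Ariyoshi, and I.~Shirakawa.
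A new algorithm for generating all the maximal independent sets.
\emph{SIAM J. Comput.} 6(3):505--517, 1977.

\end{thebibliography}
\end{document}
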